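\documentclass[journal,10pt,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,cite,booktabs}
\usepackage[lined,boxed,linesnumbered,ruled]{algorithm2e}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\OPT}{\mathrm{OPT}}

\begin{document}
\title{Beating Greedy in Online Matching with Stochastic Rewards through Sample-Path Coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this paper, we study the online assignment of requests to weighted servers when an assignment succeeds only with a given probability. The greedy policy earns half of the expected reward of a clairvoyant policy, which knows all future requests but not the outcomes of its assignments. Whether any causal policy does better for arbitrary success probabilities is a long-standing open problem. We propose a Replay-and-Boost (RB) policy and prove that it is $0.52$-competitive. The policy constructs a sample path common to itself, to counterfactual copies of itself, and to the benchmark, and it uses the copies to adjust its bids. It runs in polynomial time. The guarantee holds (i) for arbitrary weights and success probabilities, which need not be small, equal, or of product form, (ii) for arbitrary request sequences, and (iii) when servers become available again after random service times with an increasing failure rate.
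\end{abstract}

\section{Introduction}\label{Int}
Many platforms must commit a resource to a request before they know whether the commitment will pay off. An advertisement earns money only if it is clicked, and a ride or a rental only if the offer is accepted. The resource is consumed when the offer succeeds, and the request is lost when it fails. Mehta and Panigrahi \cite{MP} formulated this problem as \emph{online matching with stochastic rewards}.

Since future requests are unknown, a policy $P$ is judged by its \emph{competitive ratio}
\begin{equation}\label{ratio}
\inf_{\mathcal I}\frac{\E[R(P)\,|\,\mathcal I]}{\OPT(\mathcal I)},
\end{equation}
where $R(P)$ is its reward on the instance $\mathcal I$, and $\OPT(\mathcal I)$ is the largest expected reward of a policy that is told $\mathcal I$ in advance.

The greedy policy has ratio $1/2$ \cite{MP,GNR}, and no causal policy exceeds $1-1/e$ \cite{KVV}. Ratios above $1/2$ have been obtained when the success probabilities are equal, vanishingly small, or products of a server factor and a request factor \cite{MP,MWZ,HZ,GU,HJ}. These results leave two questions open: (i) can $1/2$ be beaten for arbitrary probabilities (see \cite{GU,HTW}), and (ii) can it still be beaten if the servers are also reusable?

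We answer the first question affirmatively, and the second for service times with an increasing failure rate (IFR). Our starting point is the method that Bedewy, Sun, and Shroff \cite{BSS} used to minimize the age of information in multi-server queues. They fix an arbitrary arrival sequence and couple the service events of a causal policy with those of any competitor, including one that knows the future arrivals. Beyond exponential service times, they use an aging property to compare a service in progress with a fresh one. We apply such a coupling to a whole family of policies at once, and we let the policy construct the coupled path while it runs. The key contributions are as follows.
\begin{itemize}
\item For arbitrary weights and success probabilities, we prove that the Replay-and-Boost (RB) policy is $0.52$-competitive (Theorem~\ref{thm1}). This remains true if the clairvoyant policy may handle the requests in any adaptively chosen order.
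\item We prove the same ratio when each server is released after a service time with its own IFR distribution (Theorem~\ref{thm2}). For such distributions, this improves on the recent ratios of \cite{BTW} even if all success probabilities are $0$ or $1$.
\item We prove an inequality for a single request that holds however the set of idle servers depends on the random choices of the policy (Lemma~\ref{lem1}). It replaces the structural properties of matchings on which the usual analysis of randomized bidding rests.
\end{itemize}
To our knowledge, this is the first ratio above $1/2$ for stochastic rewards with unrestricted probabilities. We do not determine the optimal ratio.

Section~\ref{RW} reviews related work, and Section~\ref{Model} sets up the model. Section~\ref{Res} presents the policy and its guarantees. Section~\ref{Concl} concludes, and the main proofs are in the appendices.

\section{Related Work}\label{RW}
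When every assignment succeeds, the optimal ratio is $1-1/e$. It is achieved by Ranking \cite{KVV} and, with weights, by Perturbed Greedy \cite{AGKM}. In the analysis of \cite{DJK}, each server keeps a random share of its reward and bids the rest. We use this division of the reward, but with different bids.

For stochastic rewards, equal probabilities were treated in \cite{MP}. For unequal but vanishing probabilities, the ratios $0.534$ \cite{MWZ} and $0.572$ \cite{HZ} were proved against a linear programming bound, and $0.596$ \cite{GU} and $0.611$ \cite{HJ} against the clairvoyant benchmark. The closest work is that of Goyal and Udwani \cite{GU}. They showed that Perturbed Greedy attains $1-1/e$ for probabilities of product form, by comparing it with the benchmark on common outcomes of the assignments. We use the same coupling of outcomes. The difference is that our policy samples the outcomes it has not seen and acts on them, which lets us remove every condition on the probabilities.

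For reusable servers, greedy is $1/2$-competitive for general service times, even with stochastic customer choice \cite{Gong}. The proof also couples service times across policies; see \cite{NU} for an exposition. The sharper results for unit capacities concern assignments that always succeed. For a common deterministic service time, the ratio $0.589$ of \cite{Delong} was raised to $1-1/e$ by Cheng \cite{Cheng}. For arbitrary server-dependent distributions, Bei, Tang, and Wu \cite{BTW} obtained $0.511966$ with equal weights and $0.500034$ with arbitrary weights. Their class of distributions is larger than ours. Within the IFR class, we obtain a larger ratio and also allow assignments to fail.

Two further ingredients have precedents. Simulating a policy to calibrate its own decisions is common in stochastic matching \cite{AGM}. Turning a guarantee for every weighted average into a guarantee for every element is the duality argument behind contention resolution schemes \cite{CVZ}. We implement it with exponential weights \cite{CL}.

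\section{Model and Formulation}\label{Model}
\subsection{Notations and Definitions}
We write $\one\{\cdot\}$ for an indicator and $\langle x,y\rangle$ for an inner product. A service time $S$ takes values in $(0,\infty]$ and has the tail function $\bar F(u)=\mathbb P[S>u]$. A ratio of two tail values is set to zero when its denominator is zero.
\begin{definition}\textbf{Increasing Failure Rate:}
A service time is \textbf{IFR} if, for each $h\geq0$, the ratio $\bar F(u+h)/\bar F(u)$ is non-increasing in $u\geq0$.
\end{definition}
Constant, exponential, Erlang, and uniform service times are IFR, and so is $S\equiv\infty$.

\subsection{Preliminary Propositions}
We need the following standard bound, stated for losses in $[-1,1]$.
\begin{proposition}[\cite{CL}, Theorem 2.2]\label{hedge}
Let $N$ be a finite set, $\delta>0$, and $\ell^1,\ldots,\ell^M\in[-1,1]^N$. Let $x^1$ be the uniform probability vector on $N$, and let $x^{m+1}_j$ be proportional to $x^m_je^{-\delta\ell^m_j}$. Then, for every $j\in N$,
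\[
\frac1M\sum_{m=1}^M\ell^m_j\geq\frac1M\sum_{m=1}^M\langle x^m,\ell^m\rangle-\frac{\ln|N|}{\delta M}-\frac\delta2 .
\]
\end{proposition}

\subsection{Service System Model}
There are $n$ servers, all idle at the start. Server $i$ has a weight $w_i>0$ and a service time tail $\bar F_i$. Requests $t=1,\ldots,T$ arrive at times $\tau_1\leq\cdots\leq\tau_T$. Request $t$ comes with probabilities $p_{it}\in[0,1]$, and it is either dropped or assigned at once to one idle server.

An assignment of request $t$ to server $i$ succeeds with probability $p_{it}$. A success earns $w_i$ and starts a service whose duration $S$ has tail $\bar F_i$. The server is then busy at a later request $t'$ if and only if $\tau_t+S>\tau_{t'}$. After a failure, the request leaves and the server stays idle. All outcomes and service times are independent.

The instance $\mathcal I=\{n,T,w_i,\bar F_i,\tau_t,p_{it}\}$ is \emph{arbitrary} and is fixed in advance. The case $S\equiv\infty$ is the vertex-weighted problem of online matching with stochastic rewards. We write
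\[
v_{it}=w_ip_{it},\qquad N_t=\{i:p_{it}>0\},\qquad v_t^*=\max_iv_{it},
\]
and we discard the requests with $N_t=\emptyset$.

\subsection{Assignment Policy}
Every policy may randomize. It sees the outcomes of its own assignments and, at each arrival, which servers are idle. The exact instants of past completions do not affect the future and are left out of the model.

A policy is \textbf{causal} if it knows $n$, the weights, and the service time distributions, but learns $\tau_t$ and $(p_{it})_i$ only when request $t$ arrives. It is \textbf{clairvoyant} if it knows $\mathcal I$ from the start. Let $\Pi$ be the set of clairvoyant policies.

When $S\equiv\infty$, we also consider the larger set $\Pi^+$ of clairvoyant policies that handle the requests in an order of their choice. The order may depend on the outcomes seen so far, and each request is handled at most once.

\subsection{Performance Metric}
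The reward $R(\pi)$ of a policy $\pi$ is the total weight earned by its successful assignments. We set $\OPT(\mathcal I)=\sup_{\pi\in\Pi}\E[R(\pi)\,|\,\mathcal I]$ and omit $\mathcal I$ from now on. A causal policy is \textbf{$c$-competitive} if \eqref{ratio} is at least $c$. A clairvoyant policy can drop every request but one, so
\begin{equation}\label{vmax}
v_t^*\leq\OPT\quad\text{for all }t.
\end{equation}

\section{Competitiveness Results of the RB Policy}\label{Res}
We first treat servers that are consumed by a success, and then extend the policy to IFR service times.

\subsection{Infinite Service Times}\label{Inf}
A \emph{share vector} is an element $a$ of $\mathcal A=\{0.47,\,0.6\}^n$. Its entry $a_i$ is the fraction of a reward that the analysis credits to server $i$. The policy serves each request by a rule of the following form.
\begin{definition}\textbf{The $x$-rule:}
Consider a request with values $v_j>0$ for $j\in N$, and let $x$ be a probability vector on $N$. Given a share vector $a$ and a set $I$ of idle servers, the \textbf{$x$-rule} assigns the request to the server $k\in I\cap N$ with the largest bid
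\begin{equation}\label{bid}
b_j=v_j(1-a_j)+x_jv_ja_j .
\end{equation}
Ties are broken by index. If $I\cap N=\emptyset$, the request is dropped.
\end{definition}
The second term of \eqref{bid} is the \emph{boost}. Put $\lambda=v_k(1-a_k)$, with $\lambda=0$ if the request is dropped. Put $Z_j=1$ if server $j$ is busy or is the chosen server, and $Z_j=0$ otherwise. With $\Gamma=0.5203$, define the \emph{surplus} of server $j\in N$ by
\begin{equation}\label{surplus}
g_j(a,I,x)=\lambda+v_ja_jZ_j-\Gamma v_j .
\end{equation}
If the benchmark sends the request to server $j$, it gains $v_j$ on average. The first two terms of \eqref{surplus} are the part of our own reward that we will set against this gain. Since $0\leq\lambda\leq0.53\max_iv_i$ and $-\Gamma\leq a_jZ_j-\Gamma\leq0.08$, we have $|g_j|\leq\max_iv_i$.

\begin{lemma}\label{lem1}
Let $a$ be uniform on $\mathcal A$. For all positive values $(v_j)_{j\in N}$, every probability vector $x$ on $N$, and every map $I$ from $\mathcal A$ to sets of servers,
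\[
\E\Big[\sum_{j\in N}x_j\,g_j\big(a,I(a),x\big)\Big]\geq0 .
\]
\end{lemma}
\begin{proof}See Appendix~\ref{AppA}.\end{proof}

Lemma~\ref{lem1} controls one average of the surpluses, whereas we need to control each of them. For this purpose the policy keeps a \emph{sample path}. It consists of independent Bernoulli variables $\xi_{it}$ with means $p_{it}$, one for every server and request. On this path, an assignment of request $t$ to server $i$ succeeds if and only if $\xi_{it}=1$, whichever policy makes it. The RB policy observes at most one of these variables per request and samples the others itself.

Let $x_s$ be the vector that the policy uses for request $s$. The \emph{history} $\mathcal H_t$ consists of the variables $\xi_{is}$ and the vectors $x_s$ with $s<t$. To \emph{replay} a share vector $a$ is to start with all servers idle and to serve the requests $s=1,\ldots,t-1$ by the $x_s$-rules with shares $a$, on the recorded path. Let $I_t(a)$ be the resulting set of idle servers at request $t$. The map $I_t(\cdot)$ is determined by $\mathcal H_t$.

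The \textbf{Replay-and-Boost (RB)} policy is given in Algorithm~\ref{alg}. It serves the real requests with one share vector $A$, drawn at the start. It chooses $x_t$ by replaying other share vectors and raising the boost of the servers whose surplus is low.

\begin{algorithm}[h]
\small
Draw $A$ uniformly from $\mathcal A$\;
\For{each arriving request $t$}{
$\delta_t:=10^{-4}/t^2$; \ $M:=\lceil2\ln(2n)/\delta_t^2\rceil$; \ $x^1:=$ the uniform vector on $N_t$\;
\For{$m=1,\ldots,M$}{
Draw a new $a^m$ uniformly from $\mathcal A$, and replay it to find $I_t(a^m)$\;
$g^m_j:=g_j\big(a^m,I_t(a^m),x^m\big)$ for $j\in N_t$, using the values $v_{jt}$\;
Let $x^{m+1}$ be the probability vector with $x^{m+1}_j\propto x^m_j\exp(-\delta_tg^m_j/v_t^*)$\;
}
$x_t:=x^m$ for an index $m$ drawn uniformly from $\{1,\ldots,M\}$\;
Serve the request by the $x_t$-rule with the shares $A$ and the real idle servers\;
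Record the outcome as $\xi_{kt}$ if server $k$ was chosen, and sample all other $\xi_{it}$ independently\;
}
\caption{The RB policy.}\label{alg}
\end{algorithm}

The policy is causal and does not need to know $T$. Request $t$ takes $O(nt^5\log(2n))$ arithmetic and sampling operations.

\begin{lemma}\label{lem2}
Under the RB policy, the set of idle servers at request $t$ is $I_t(A)$. Moreover, for every $j\in N_t$,
\begin{equation}\label{each}
\E\big[g_j\big(A,I_t(A),x_t\big)\,\big|\,\mathcal H_t\big]\geq-\delta_tv_t^* .
\end{equation}
\end{lemma}
\begin{proof}See Appendix~\ref{AppB}.\end{proof}

Given $\mathcal H_t$, the decision of a deterministic clairvoyant policy on the same path is already fixed. Thus \eqref{each} applies to the server that it chooses, which leads to our first main result.

\begin{theorem}\label{thm1}
Suppose that all service times are infinite. Then, for every instance and every $\pi\in\Pi^+$ whose expected reward is at least $\OPT$,
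\[
\E[R(\mathrm{RB})]\geq0.52\,\E[R(\pi)].
\]
In particular, the RB policy is $0.52$-competitive for vertex-weighted online matching with stochastic rewards and arbitrary probabilities, against both $\Pi$ and $\Pi^+$.
\end{theorem}
\begin{proof}See Appendix~\ref{AppC}.\end{proof}

\subsection{IFR Service Time Distributions}\label{IFR}
When servers are released, the sample path must also end the services of all policies in a consistent way. For $s<t$, let
\[
\sigma_i(s,t)=\frac{\bar F_i(\tau_t-\tau_s)}{\bar F_i(\tau_{t-1}-\tau_s)} .
\]
We add to the path independent variables $U_{it}$ that are uniform on $(0,1)$. Consider a service on server $i$ that began at request $s$ and is in progress just after request $t-1$. On the path, it is still in progress when request $t$ arrives if and only if $U_{it}\leq\sigma_i(s,t)$. This rule gives the correct service dynamics under every policy.

\begin{lemma}\label{lem3}
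Let $\bar F_i$ be IFR. Suppose that two policies on the same path begin services on server $i$ at requests $s$ and $s'$, where $s\leq s'$. If the first service is in progress when request $t>s'$ arrives, then so is the second.
\end{lemma}
\begin{proof}
We have $U_{iu}\leq\sigma_i(s,u)$ for all $s<u\leq t$. The IFR property gives $\sigma_i(s,u)\leq\sigma_i(s',u)$ for $u>s'$. Hence the second service survives each of the steps $u=s'+1,\ldots,t$.
\end{proof}

The RB policy needs one more step, carried out as soon as request $t$ arrives. It records the variables $U_{it}$, independently over $i$, as follows.
\begin{itemize}
\item If server $i$ was idle just after request $t-1$ (or $t=1$), then $U_{it}$ is drawn uniformly from $(0,1)$.
\item Otherwise, let $s$ be the request at which its service began. Then $U_{it}$ is drawn uniformly from $(0,\sigma_i(s,t))$ if the server is still busy, and from $(\sigma_i(s,t),1)$ if it is now idle.
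\end{itemize}
The history $\mathcal H_t$ now includes the variables $U_{is}$ with $s\leq t$, and replays use them to release servers. Appendix~\ref{AppB} proves Lemma~\ref{lem2} in this generality.

\begin{theorem}\label{thm2}
Suppose that the service time of each server is IFR, with a distribution that may depend on the server. Then, for every instance,
\[
\E[R(\mathrm{RB})]\geq0.52\,\OPT .
\]
\end{theorem}
\begin{proof}See Appendix~\ref{AppC}.\end{proof}

\begin{corollary}
The RB policy is $0.52$-competitive for vertex-weighted online matching with unit-capacity reusable resources and resource-dependent IFR durations. This includes any mixture of constant, exponential, and infinite durations across resources.
\end{corollary}
\begin{proof}
Take $p_{it}\in\{0,1\}$ in Theorem~\ref{thm2}.
\end{proof}

\subsection{Discussion}
\subsubsection{Plain Bids vs. Boosted Bids}
Without the boost, the surplus of a server can be negative on average. Take two servers of value $1$, with bids $1-a_j$ and ties resolved in favor of server~2. Let both be busy when $a_1=0.47$ and both be idle otherwise. Then $\E[\lambda+a_1Z_1]=0.4675<1/2$, because the availability of server~2 depends on the share of server~1. The replays detect such dependence and the boost offsets it. When $x$ is spread over many servers, the boosts are small, but the independent shares then average out. Lemma~\ref{lem1} covers both extremes and everything between them.

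\subsubsection{NBU vs. IFR}
The New-Better-than-Used (NBU) property used in \cite{BSS} compares a service in progress with a fresh one. Our replays contain services of many different ages, and a single variable $U_{it}$ must order all of them without reference to the benchmark. This is why we assume the stronger IFR property.

\subsubsection{Clairvoyant vs. Linear Programming Benchmarks}
Our benchmark is the best clairvoyant policy, as in \cite{GU,Gong}. The proof runs that policy on the common path. It therefore gives no guarantee against the larger linear programming bound of \cite{MP}.

\section{Conclusions}\label{Concl}
We showed that the greedy ratio $1/2$ is not optimal for online matching with stochastic rewards and arbitrary probabilities. The RB policy achieves $0.52$ in polynomial time, and it keeps this ratio when servers return after IFR service times. The optimal ratio, which lies between $0.52$ and $1-1/e$, remains open. The constant comes from Lemma~\ref{lem1}, so any share distribution that improves that lemma also improves both theorems.

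\appendices
\section{Proof of Lemma~\ref{lem1}}\label{AppA}
Define
\[
\bar v=\sum_{j\in N}x_jv_j,\qquad c_j=x_jv_ja_j,\qquad K(\theta)=\sum_{j\in N}c_j\one\{b_j\leq\theta\},\qquad L=\max_{\theta\geq0}\,\big(K(\theta)-\theta\big).
\]
All bids are positive, so $K(0)=0$ and $L\geq0$. The maximum is attained because $K$ is a right-continuous step function. The proof has five steps.

\emph{Step 1: Removing the idle set.} Let $\theta$ be the winning bid, with $\theta=0$ if the request is dropped. The bid of a winner $k$ equals $\lambda+c_k$, and every server that bids more than $\theta$ is busy. Hence
\[
\sum_{j\in N}x_j(\lambda+v_ja_jZ_j)=\theta+\sum_{j\in N\setminus I(a)}c_j\geq\theta+\sum_{j:\,b_j>\theta}c_j\geq\sum_{j\in N}c_j-L .
\]
Since $\E[\sum_jc_j]=0.535\,\bar v$ and $0.535-\Gamma=0.0147$, it suffices to show that
\begin{equation}\label{goal}
\E[L]\leq0.0147\,\bar v .
\end{equation}

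\emph{Step 2: Replacing the maximum by an integral.} We claim that
\begin{equation}\label{smooth}
L\leq\int_0^{2\bar v}\exp\Big(\frac{20K(\theta)}{\theta}-21\Big)d\theta+\frac{e^{-21}}{20}\,\bar v .
\end{equation}
Assume that $L>0$. Let $\theta^*$ attain the maximum and put $K^*=K(\theta^*)$, so that $0<\theta^*<K^*\leq\bar v$. For $\theta\geq\theta^*$, we have $K(\theta)/\theta\geq K^*/\theta\geq2-\theta/K^*$. The integral is therefore at least
\[
\int_{\theta^*}^{2K^*}\exp\Big(19-\frac{20\theta}{K^*}\Big)d\theta=\frac{K^*}{20}\Big[\exp\Big(\frac{20L}{K^*}-1\Big)-e^{-21}\Big].
\]
Now \eqref{smooth} follows from $e^{u-1}\geq u$.

\emph{Step 3: Separating the servers.} Let $\alpha$ be uniform on $\{0.47,0.6\}$. For a scalar $x\in(0,1]$ and $s>0$, define
\[
\psi(x,s)=\frac1x\ln\E\Big[\exp\Big(\frac{20x\alpha}{s}\,\one\{1-(1-x)\alpha\leq s\}\Big)\Big].
\]
Servers with $x_j=0$ do not contribute to $K$ and are omitted. The shares are independent and $\sum_jx_j=1$. By the convexity of the exponential function,
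\begin{equation}\label{jensen}
\E\big[e^{20K(\theta)/\theta}\big]=\exp\Big(\sum_jx_j\psi(x_j,\theta/v_j)\Big)\leq\sum_jx_j\,e^{\psi(x_j,\theta/v_j)} .
\end{equation}

\emph{Step 4: Integrating for one server.} Fix $x\in(0,1]$. The two possible bids of a server of value $1$ are
\[
B_1=0.4+0.6x\quad\text{and}\quad B_2=0.53+0.47x,
\]
and they satisfy $B_1\leq B_2\leq2B_1$. Put
\[
r=\frac{12x}{B_1},\qquad y_1=\frac1x\ln\frac{1+e^r}{2},\qquad y_2=\frac{10.7}{B_2}+\frac{0.845\,x}{B_2^2}.
\]
Step~5 shows that $y_1\geq11$ and $10.7\leq y_2\leq20.2$. There are three ranges of $s$.
\begin{itemize}
\item If $s<B_1$, then $\psi(x,s)=0$.
\item If $B_1\leq s<B_2$, then $\psi(x,s)=x^{-1}\ln\big((1+e^{12x/s})/2\big)\leq y_1B_1/s$. This holds because $u\mapsto\ln((1+e^u)/2)$ is convex and vanishes at $0$.
\item If $s\geq B_2$, then $\psi(x,s)=10.7/s+x^{-1}\ln\cosh(1.3x/s)\leq10.7/s+0.845x/s^2\leq y_2B_2/s$. Here we used $\ln\cosh u\leq u^2/2$.
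\end{itemize}
In particular, $\psi(x,s)\leq10.1$ outside $[B_1,2B_2]$.

By convexity, $-2\ln(1-z)\leq(4\ln2)z\leq2.8z$ on $[0,1/2]$. For $y>2.8$, the substitution $z=1-B/s$ thus gives
\[
\int_B^{2B}e^{yB/s-21}ds=Be^{y-21}\int_0^{1/2}\frac{e^{-yz}}{(1-z)^2}dz\leq\frac{Be^{y-21}}{y-2.8}=:J(B,y).
\]
Write $J_l=J(B_l,y_l)$ for $l=1,2$. For every $v>0$, we obtain
\begin{equation}\label{oneserver}
\int_0^{2\bar v}e^{\psi(x,\theta/v)-21}d\theta\leq v\,(J_1+J_2)+2e^{-10.9}\,\bar v .
\end{equation}

\emph{Step 5: Showing that $J_1+J_2\leq0.0146$.} The function $J(B,y)$ increases in $B$, and it increases in $y$ for $y>3.8$. As $x$ increases over $(0,1]$, the parameter $r$ increases over $(0,12]$, and
\[
x=\frac{2r}{3(20-r)},\qquad B_1=\frac{8}{20-r},\qquad y_1=\frac32(20-r)\,\phi(r),\qquad\phi(r)=\frac1r\ln\frac{1+e^r}{2}.
\]

Consider $J_2$ first. Differentiation gives $dy_2/dx\leq-4.18/B_2^2$. Hence $y_2$ is decreasing and lies between $10.7$ and $10.7/0.53<20.2$. It follows that
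\[
\frac{d\ln J_2}{dx}=\frac{0.47}{B_2}+\frac{dy_2}{dx}\Big(1-\frac1{y_2-2.8}\Big)\leq\frac{0.47B_2-3.6}{B_2^2}<0 .
\]
So, on any interval of $r$, the term $J_2$ is at most its value at the left end.

Now consider $J_1$. We have $\phi(r)=\int_0^1(1+e^{-ur})^{-1}du$, which is increasing and concave for $r\geq0$. Therefore $y_1''=\frac32[(20-r)\phi''-2\phi']\leq0$, so $y_1$ is concave in $r$. Its values at the ends are $15$ and $11.30\ldots$, which gives $y_1\geq11$. Using $\phi'(r)=[(1+e^{-r})^{-1}-\phi(r)]/r$, we find
\[
y_1'(3)>0.24,\qquad y_1(3.4)<20.065,\qquad-0.023<y_1'(3.4)<0,\qquad y_1'(4)<-0.34 .
\]
By concavity, these values have three consequences.
\begin{itemize}
\item On $(0,3]$, the function $y_1$ is increasing.
\item On $[3,12]$, we have $y_1\leq20.065+0.4\times0.023<20.08$.
\item On $[4,12]$, the term $J_1$ is decreasing, because
\[
\frac{d\ln J_1}{dr}=\frac1{20-r}+y_1'\Big(1-\frac1{y_1-2.8}\Big)\leq\frac18-0.34\times0.87<0 .
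\]
\end{itemize}
Both terms decrease on $[4,12]$, so only $r\leq4$ needs to be checked. Table~\ref{tab} does this on six intervals. It uses $B_1$ at the right end and $(B_2,y_2)$ at the left end. For $y_1$, it uses the value at the right end in the first four rows and the bound $20.08$ in the last two. Every sum is below $0.0146$.

\begin{table}[h]
\centering
\caption{Upper bounds for Step 5. All entries are rounded up.}\label{tab}
\begin{tabular}{cccccccc}
\toprule
$r$ & $B_1$ & $y_1$ & $J_1$ & $B_2$ & $y_2$ & $J_2$ & $J_1+J_2$\\
\midrule
$(0,1]$   & 0.42106 & 17.674 & 0.00102 & 0.53000 & 20.189 & 0.01355 & 0.01457\\
$[1,2]$   & 0.44445 & 19.357 & 0.00520 & 0.54650 & 19.679 & 0.00865 & 0.01385\\
$[2,2.5]$ & 0.45715 & 19.801 & 0.00811 & 0.56482 & 19.141 & 0.00539 & 0.01350\\
$[2.5,3]$ & 0.47059 & 20.022 & 0.01028 & 0.57477 & 18.861 & 0.00422 & 0.01450\\
$[3,3.5]$ & 0.48485 & 20.080 & 0.01119 & 0.58530 & 18.572 & 0.00328 & 0.01447\\
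$[3.5,4]$ & 0.50000 & 20.080 & 0.01154 & 0.59647 & 18.275 & 0.00253 & 0.01407\\
\bottomrule
\end{tabular}
\end{table}

Finally, take expectations in \eqref{smooth} and apply \eqref{jensen} and \eqref{oneserver}. We get
\[
\E[L]\leq0.0146\sum_jx_jv_j+\Big(2e^{-10.9}+\frac{e^{-21}}{20}\Big)\bar v\leq0.01464\,\bar v .
\]
This proves \eqref{goal} and hence the lemma. \qed

\section{Proof of Lemma~\ref{lem2}}\label{AppB}
We work in the model of Section~\ref{IFR}. Deleting the variables $U_{it}$ gives the model of Section~\ref{Inf}.

\emph{Step 1: The recorded path can be drawn in advance.} Consider a second experiment in which all $\xi_{it}$ and $U_{it}$ are drawn at the start, independently of $A$ and of the draws used to compute the vectors $x_t$. These variables drive the real system, and the policy reads them instead of sampling them. We show by forward induction that the two experiments give the same joint law to $A$, the recorded variables, the vectors $x_t$, and the real trajectory.

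Suppose that the laws agree through request $t-1$, and condition on everything up to that point. In both experiments, the services in progress survive to request $t$ independently, with probabilities $\sigma_i(s,t)$. Given these survival events, the variables $U_{it}$ of the second experiment have exactly the laws from which the policy samples in the first. Next, $x_t$ is the same function of $\mathcal H_t$ and of new draws in both experiments, and the assignment is made by the same rule. Finally, in both experiments the variables $\xi_{it}$, including the observed one, are independent with means $p_{it}$. This completes the induction.

From now on we use the second experiment. The vectors $x_t$ are computed from the path and from the draws $a^m$ and $m$, without using $A$. Hence $A$ is independent of all of these jointly. Moreover, the real system and the replay of $A$ apply the same rules on the same path. The real idle set at request $t$ is therefore $I_t(A)$.

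\emph{Step 2: Balancing the surpluses.} Condition on $\mathcal H_t$, which fixes the map $I_t(\cdot)$. The vector $x^m$ depends only on $a^1,\ldots,a^{m-1}$, so it is independent of $a^m$. Lemma~\ref{lem1} gives
\[
\E\big[\langle x^m,g^m\rangle\,\big|\,\mathcal H_t\big]\geq0 .
\]
Apply Proposition~\ref{hedge} to each realization of the losses $\ell^m=g^m/v_t^*\in[-1,1]^{N_t}$. By the choice of $M$, we have $\ln|N_t|/(\delta_tM)\leq\delta_t/2$. Taking expectations, we obtain
\[
\frac1M\sum_{m=1}^M\E\big[g_j\big(a^m,I_t(a^m),x^m\big)\,\big|\,\mathcal H_t\big]\geq-\delta_tv_t^*\qquad\text{for all }j\in N_t .
\]
Given $\mathcal H_t$, the pairs $(a^m,x^m)$ and $(A,x^m)$ have the same law. Also, $x_t$ equals $x^m$ for an independent uniform index $m$. Thus the left side is the conditional expectation in \eqref{each}. \qed

\section{Proofs of Theorems~\ref{thm1} and~\ref{thm2}}\label{AppC}
Run the RB policy and a clairvoyant policy $\pi$ on the same path, drawn in advance as in Appendix~\ref{AppB}. By conditioning on the private randomness of $\pi$, we may assume that $\pi$ is deterministic.

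Let $P_{it}$ and $O_{it}$ be the indicators that RB and $\pi$, respectively, assign request $t$ to server $i$. Let $\lambda_t$, $Z_{it}$, and $g_{it}$ be the quantities in \eqref{surplus} for the real decision of RB at request $t$. Assignments outside $N_t$ have no effect, so all sums below are over $i\in N_t$. The key step is the following sample-path comparison.

\begin{lemma}\label{lem4}
For $\pi\in\Pi$ with IFR service times, and for $\pi\in\Pi^+$ with infinite service times, every server $i$ satisfies
\[
\sum_tO_{it}\,\xi_{it}\,Z_{it}\leq\sum_tP_{it}\,\xi_{it}.
\]
\end{lemma}
\begin{proof}
Suppose that $O_{it}\xi_{it}Z_{it}=1$. Under RB, server $i$ is either busy when request $t$ arrives, or it receives request $t$ and succeeds. In both cases, RB has a service on server $i$ in progress just after request $t$. Let $s(t)\leq t$ be the request at which that service began. Then $P_{i,s(t)}\xi_{i,s(t)}=1$, so it suffices to show that the map $t\mapsto s(t)$ is injective.

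With infinite service times, $\pi$ has at most one success on server $i$, and there is nothing to prove. Otherwise, suppose that $t<t'$ and $s(t)=s(t')=s$. The service that RB began at $s\leq t$ is in progress when request $t'$ arrives. By Lemma~\ref{lem3}, so is the service that $\pi$ began at $t$. This contradicts $O_{it'}=1$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm1} and~\ref{thm2}]
For $\pi\in\Pi$, put $\mathcal G_t=\mathcal H_t$. For $\pi\in\Pi^+$, let $\mathcal G_t$ consist of $\mathcal H_t$ and the variables $\xi_{is}$ with $s>t$. In both cases, the following facts hold.
\begin{itemize}
\item The indicators $O_{it}$ are determined by $\mathcal G_t$. Indeed, $\pi$ decides on request $t$ before it sees any outcome of that request.
\item The vector $(\xi_{it})_i$ is independent of $(\mathcal G_t,A,x_t)$.
\item Inequality \eqref{each} holds with $\mathcal G_t$ in place of $\mathcal H_t$. Indeed, the outcomes of later requests are independent of $(\mathcal H_t,A,x_t)$.
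\end{itemize}

Split each reward $w_i$ earned by RB into $(1-A_i)w_i$ and $A_iw_i$, and apply Lemma~\ref{lem4} to the second part:
\[
R(\mathrm{RB})\geq\sum_{t,i}(1-A_i)\,w_iP_{it}\xi_{it}+\sum_{t,i}A_iw_i\,O_{it}\xi_{it}Z_{it}.
\]
The variables $P_{it}$, $O_{it}$, and $Z_{it}$ are functions of $(\mathcal G_t,A,x_t)$. We may therefore replace $\xi_{it}$ by $p_{it}$ when taking expectations. Since $\lambda_t\geq0$ and $\sum_iO_{it}\leq1$, this yields
\begin{align*}
\E[R(\mathrm{RB})]&\geq\sum_t\E\Big[\lambda_t+\sum_iO_{it}v_{it}A_iZ_{it}\Big]
\geq\sum_{t,i}\E\big[O_{it}\,(\lambda_t+v_{it}A_iZ_{it})\big]\\
&=\Gamma\sum_{t,i}v_{it}\,\E[O_{it}]+\sum_{t,i}\E\big[O_{it}\,\E[g_{it}\,|\,\mathcal G_t]\big]
\geq\Gamma\,\E[R(\pi)]-\sum_t\delta_tv_t^* .
\end{align*}
By \eqref{vmax}, the last sum is at most $10^{-4}(\pi^2/6)\,\OPT<0.0002\,\OPT$. Hence
\begin{equation}\label{final}
\E[R(\mathrm{RB})]\geq0.5203\,\E[R(\pi)]-0.0002\,\OPT .
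\end{equation}
Averaging over the private randomness of $\pi$ extends \eqref{final} to randomized policies. Taking the supremum over $\pi\in\Pi$ proves Theorem~\ref{thm2}. If $\pi\in\Pi^+$ and $\E[R(\pi)]\geq\OPT$, then \eqref{final} gives the inequality of Theorem~\ref{thm1}. The remaining policies in $\Pi^+$ earn less than $\OPT$ and are covered by Theorem~\ref{thm2}.
\end{proof}

\end{document}
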